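\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\Csix}{\mathrm C(6)}
\newcommand{\CT}{\mathrm C(4)\text{--}\mathrm T(4)}

\title{Flats and Curvature in $\mathrm C(6)$ Small Cancellation Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct finite $\Csix$ and $\CT$ presentations of groups that are not CAT(0), even virtually. In particular, systolic groups need not be CAT(0). We also prove flat closing for $\Csix$ groups: a group with a finite $\Csix$ presentation is hyperbolic unless it contains $\Z^2$, and one can decide which case occurs.
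\end{abstract}

\maketitle

\section*{Introduction}

The small cancellation conditions $\Csix$, $\CT$ and $\mathrm C(3)$--$\mathrm T(6)$ are modelled on the three regular tilings of the Euclidean plane. Each makes minimal disc diagrams nonpositively curved in a combinatorial sense, see Chapter V of \cite{LS}. For $\Csix$ the basic consequence is Greendlinger's Lemma. Its modern form is due to McCammond and Wise \cite{MW}, and Jankiewicz \cite{Ja} reproved it and carried it over to cubical presentations.

One would like to know how much of this curvature passes from the diagrams to the groups. A group with a finite $\mathrm C'(\frac16)$ presentation is hyperbolic, and by a theorem of Wise \cite{Wcub} it acts properly and cocompactly on a CAT(0) cube complex. The condition $\Csix$ does not restrict the lengths of pieces, and it leaves two basic questions. Is $\Z^2$ the only obstruction to hyperbolicity? Is the group CAT(0), i.e.\ does it act properly and cocompactly on a proper CAT(0) space? We answer both.

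\begin{mainthm}\label{closing}
A group with a finite $\Csix$ presentation is hyperbolic if and only if it has no subgroup isomorphic to $\Z^2$. There is an algorithm that decides, from the presentation, whether the group is hyperbolic.
\end{mainthm}

This is the $\Csix$ case of Gromov's flat closing problem \cite[6.B$_3$]{Gr}. Ivanov and Schupp \cite{IS} showed that hyperbolicity fails exactly when reduced diagrams contain arbitrarily large parts of the hexagonal tiling. What has to be proved is therefore that a certain set of tiles, if it tiles the plane at all, also tiles it periodically. General tile sets do not behave in this way, and neither do the four-way deterministic ones that come from square complexes \cite{KP}. If every piece is a single edge, then flats are isolated and Theorem~\ref{closing} follows from work of Wise, see \cite{Hr}. With longer pieces flats can branch, as studied by Bigdely and Wise \cite{BW} and by Munro and Petyt \cite{MP}. The passage in the opposite direction, from $\Z^2$ to a flat, is treated by Duda \cite{Dflat}.

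The second question has a negative answer.

\begin{mainthm}\label{main}
There are a compact $\Csix$ complex $X$ and a homotopy equivalent compact $\CT$ complex $X'$, each with twelve $2$-cells, such that no finite index subgroup of $\pi_1X$ acts properly by semisimple isometries on a complete \emph{CAT(0)} space.
\end{mainthm}

\begin{maincor}\label{cor}
For each of the conditions $\Csix$ and $\CT$ there is a finite presentation satisfying it whose group does not virtually embed in a \emph{CAT(0)} group, and does not act properly on a finite-dimensional \emph{CAT(0)} cube complex. There are systolic groups, and there are quadric groups, that are not \emph{CAT(0)}.
\end{maincor}

Systolic groups \cite{JS} and quadric groups \cite{Ho} were introduced as combinatorial counterparts of CAT(0) groups. We know of no earlier example in either class that is not CAT(0). Complexes satisfying the third condition $\mathrm C(3)$--$\mathrm T(6)$ do carry locally CAT(0) metrics \cite{Dtor,Gui}, so the question is now settled for all three Euclidean conditions. The closest earlier result is that of Munro and Petyt \cite{MP}, who answered a question of Jankiewicz by finding a $\Csix$ group that is not cocompactly cubulated. Their group is CAT(0). A hyperbolic group that is not CAT(0) was recently constructed in \cite{OAI}; our example is independent of it. Our group contains $\Z^2$, and we do not decide whether $\mathrm C(7)$ groups are CAT(0).

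Both theorems come from one feature of the condition $\Csix$. When several rows of hexagons are attached along a line, the points at which they are divided into hexagons must interleave. With three rows this is so rigid that the line is forced to be periodic, which leads to Theorem~\ref{closing}. On the other hand, two adjacent rows of regular hexagons are offset by half a hexagon, and three rows cannot be pairwise offset in this way. So branching produces a shear. In Theorem~\ref{main} we let the shear accumulate along a loop and detect it with translation lengths. Translation lengths were used to exclude CAT(0) actions by Gersten \cite{Ge}, and we use them as Kapovich and Leeb did for graph manifolds \cite{KL}.

There are five sections. Section~1 fixes the terminology and introduces honeycombs. Section~2 recalls how honeycombs are related to hyperbolicity. In Section~3 we study rows of hexagons along a line, and in Section~4 we prove Theorem~\ref{closing}. Section~5 contains the construction for Theorem~\ref{main}, and depends only on Section~1.

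\section{Basic definitions}

\subsection{Pieces}
Let $G=\langle A\mid R\rangle$ be a finite presentation. We assume that the words in $R$ are cyclically reduced, and that $R$ is closed under inversion and cyclic permutation. A \emph{piece} is a nonempty word that is a prefix of two distinct elements of $R$. Inverses and nonempty subwords of pieces are pieces. The presentation satisfies $\mathrm C(p)$ if no element of $R$ is a concatenation of fewer than $p$ pieces. It satisfies $\mathrm T(4)$ if the link of the vertex of the presentation complex has no cycle of length three.

Let $X$ be a compact connected combinatorial $2$-complex with immersed attaching maps. Taking the edges as generators and the boundary paths of the $2$-cells as relators gives a presentation of $\pi_1X*F$, where $F$ is free. We say that $X$ satisfies a small cancellation condition if this presentation does. For $\mathrm C(p)$ this agrees with the definition in \cite{Ja}.

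\subsection{Barriers}
A \emph{barrier} in the boundary cycle of a $2$-cell is a subpath that is not a piece. For instance, a subpath is a barrier if it occurs only once in all the boundary cycles, read in both directions. The \emph{interior} of a barrier is its set of inner vertices, regarded as points of the boundary cycle.

\begin{lem}\label{barrier}
If every boundary cycle has $p$ barriers with pairwise disjoint interiors, then $\mathrm C(p)$ holds.
\end{lem}
\begin{proof}
A decomposition of the cycle into pieces has a division point in the interior of each barrier.
\end{proof}

\subsection{Greendlinger's Lemma}
The \emph{area} of a word that is trivial in $G$ is the least number of $2$-cells in a disc diagram for it. We use the fundamental theorem of $\Csix$ theory in the following form.

\begin{thm}[see {\cite{MW}, \cite[Theorem 1]{Ja}}]\label{greendlinger}
Assume $\Csix$, and let $w$ be a nonempty freely reduced word that is trivial in $G$. Then $w=w_1uw_2$, where $uv\in R$ for a concatenation $v$ of at most three pieces, and $w_1v^{-1}w_2$ has smaller area than $w$.
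\end{thm}

Indeed, a minimal diagram for $w$ is a single $2$-cell or has at least two spurs or shells of degree $\leq3$. One of these is away from the base point, and it is not a spur because $w$ is reduced.

\subsection{Honeycombs}
From here to the end of Section~4 the presentation satisfies $\Csix$. Let $\T$ be the tiling of the plane by regular hexagons. We call its edges \emph{sides}.

\begin{defi}
A \emph{honeycomb} is a labelling of the oriented sides of $\T$ by nonempty words, with inverse words on opposite orientations, such that the six labels around each hexagon concatenate, without cancellation, to an element of $R$. It is \emph{doubly periodic} if it is invariant under two independent translations of $\T$.
\end{defi}

Only finitely many words can occur as labels, so the set of honeycombs is compact in the product topology. It is invariant under all symmetries of $\T$. Two honeycombs \emph{agree on a hexagon} if they give the same labels to its six sides. Given a honeycomb, we subdivide each side into edges labelled by letters.

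\begin{lem}\label{basic}
In a honeycomb the following hold.
\begin{enumerate}[$(1)$]
\item Distinct edges leaving a vertex have distinct labels.
\item The label of a side is the longest common prefix of the boundary words of the two hexagons containing it, read starting with that side. It is a piece.
\item The label of two consecutive sides of a hexagon is not a piece.
\end{enumerate}
\end{lem}
\begin{proof}
Any two edges at a vertex are consecutive in the boundary of a hexagon, which gives (1). By (1), the two words in (2) differ in the letter that follows the side. If (3) failed, the boundary word would be a concatenation of five pieces.
\end{proof}

The hexagons of $\T$ fall into parallel \emph{rows} in three ways. A side shared by two hexagons of a row is a \emph{rung} of that row. The other sides of its hexagons form two zigzag \emph{lines}. Let $K_m$ be the union of the hexagons at most $m$ steps from a fixed hexagon.

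\section{Honeycombs and hyperbolicity}

The two lemmas of this section are known, see \cite{IS} and \cite{BW}. We prove them in the form in which we need them.

\begin{lem}\label{nohoneycomb}
If there is no honeycomb, then $G$ is hyperbolic.
\end{lem}
\begin{proof}
We prove a linear isoperimetric inequality. It is enough to consider a minimal diagram $D$ that is homeomorphic to a disc. Let $n$ be its boundary length. Erase the interior vertices of valence $2$. Then each interior edge is labelled by a piece, so a face with no boundary edge has at least six edges. Let $d(v)$ be the valence of a vertex and $s(f)$ the number of edges of a face. Euler's formula gives
\[6=\sum_v\big(6-2d(v)\big)+\sum_f\big(6-s(f)\big)-n.\]
There are $n$ boundary vertices, and at most $n$ faces have a boundary edge. Hence
\[\sum_{v\notin\partial D}\big(2d(v)-6\big)+\sum_{v\in\partial D}2d(v)+\sum_f{}'\big(s(f)-6\big)\leq10n,\]
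where the last sum runs over the faces with no boundary edge. All terms are nonnegative.

Call a face \emph{regular} if it is disjoint from $\partial D$, has six edges, and has only vertices of valence $3$. Since $d\leq2(2d-6)$ for $d\geq4$, at most $20n$ faces are not regular.

By compactness there is $m$ such that $K_m$ has no labelling as in the definition of a honeycomb. Give each regular face the metric of a regular hexagon. For some $N=N(m)$, if all faces within $N$ steps of a face $f$ were regular, then the exponential map at the centre of $f$ would be defined on $K_m$ and would pull back such a labelling. So each face is within $N$ steps of a face that is not regular. A face has at most $L$ neighbours across edges, where $L$ is the greatest length of a relator. Thus $D$ has at most $20(L+1)^Nn$ faces.
\end{proof}

\begin{lem}\label{embed}
If there is a doubly periodic honeycomb, then $G$ contains $\Z^2$.
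\end{lem}
\begin{proof}
Fix a vertex $o$ of $\T$. To a period $t$ assign the element of $G$ read along any path from $o$ to $o+t$. This is a homomorphism $\Z^2\to G$. To see that it is injective, we show that a path with distinct endpoints never has a label that is trivial in $G$.

Otherwise choose such a path $P$ whose label has least area, and remove its backtracks. By Lemma~\ref{basic}(1) the label is freely reduced. Let $u,v$ be given by Theorem~\ref{greendlinger}, and let $U$ be the subpath of $P$ labelled $u$. By $\Csix$, the word $u$ is not a concatenation of fewer than three pieces. Cut $U$ at the vertices of $\T$ into parts $U_1,\dots,U_k$. Each is labelled by a piece, so $k\geq3$. If $k=3$, the label of $U_1U_2$ is not a piece. If $k\geq4$, the label of $U_2U_3$ is not a piece, by Lemma~\ref{basic}(3).

In both cases $U$ has a subpath that lies on the boundary of a hexagon $H$ and is not labelled by a piece. Read from the start of this subpath, the boundary word of $H$ and the cyclic word $uv$ therefore coincide. By Lemma~\ref{basic}(1), all of $U$ lies on $\partial H$, and the complementary arc is labelled $v$. Replacing $U$ by this arc keeps the endpoints of $P$ and lowers the area, a contradiction.
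\end{proof}

\section{Rows along a line}

Let $\lambda$ be a bi-infinite reduced word. We number the positions between its letters by the integers, and write $\lambda[m,n]$ for the subword between positions $m<n$.

\begin{defi}
A \emph{fringe} along $\lambda$ consists of an increasing sequence of integers $(f_i)_{i\in\Z}$, called \emph{feet}, and of \emph{cell words}
\[w_i=\lambda[f_i,f_{i+1}]\;\rho_{i+1}\;o_i\;\rho_i^{-1}\in R,\]
written without cancellation, where each $\rho_i$ is a piece and each $o_i$ is a concatenation of two pieces. We call $[f_i,f_{i+1}]$ the \emph{interval} of $w_i$, and $\rho_i$ the \emph{rung} at $f_i$. Fringes with the same feet and the same cell words are regarded as equal.
\end{defi}

A row of a honeycomb defines a fringe along the word on each of its two lines. The two rows that meet along a line define distinct fringes.

We will use two facts about a fringe. First, $\lambda[f_i,f_{i+1}]$ is not a piece, since otherwise $w_i$ would be a concatenation of five pieces. Second, \emph{the cyclic word $w_i$ leaves $\lambda$ exactly at its two feet}. Indeed, $w_{i+1}$ is cyclically reduced, so the first letter of $\rho_{i+1}$ differs from the letter of $\lambda$ after $f_{i+1}$. In the same way, the last letter of $\rho_i^{-1}$ differs from the letter of $\lambda$ before $f_i$.

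\begin{lem}\label{interleave}
Let $F,F'$ be distinct fringes along $\lambda$. Then no interval of one is contained in an interval of the other. Hence they have no common foot, and their feet alternate.
\end{lem}
\begin{proof}
Suppose $[f_i,f_{i+1}]\subset[f'_j,f'_{j+1}]$. Read from position $f_i$, the cyclic words $w_i$ and $w'_j$ both begin with $\lambda[f_i,f_{i+1}]$. This is not a piece, so the two words are equal. They leave $\lambda$ at the same positions, so the two intervals are equal. The next intervals of $F$ and $F'$ now have a common endpoint, so one contains the other, and the argument repeats. The same holds for the preceding intervals. Thus $F=F'$.
\end{proof}

In particular a fringe is determined by $\lambda$ and its feet. A fringe is \emph{periodic}, with \emph{period} $p>0$, if the shift by $p$ preserves $\lambda$ and the set of feet. The shift then preserves the cell words too.

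\begin{lem}\label{sameperiod}
If one fringe along $\lambda$ has period $p$, then every fringe along $\lambda$ has period $p$, with the same number of feet in a period.
\end{lem}
\begin{proof}
Let $F$ satisfy $f_{i+n}=f_i+p$, and let $F'\neq F$. By Lemma~\ref{interleave} we can number the feet of $F'$ so that $f_i<f'_i<f_{i+1}$. The shift of $F'$ by $p$ is a fringe $F''$ along $\lambda$, with feet $f''_i=f'_{i-n}+p$, and again $f_i<f''_i<f_{i+1}$.

Suppose $F''\neq F'$. By Lemma~\ref{interleave} the difference $f''_i-f'_i$ is never zero, and its sign does not change from $i$ to $i+1$. This difference equals $\varphi(i-n)-\varphi(i)$, where $\varphi(i)=f'_i-f_i$. So $\varphi$ is strictly monotone on $n\Z$. But $\varphi$ takes integer values between $0$ and the greatest length of a relator, a contradiction.
\end{proof}

The next lemma is the key to Theorem~\ref{closing}. Two rows along a line may be continued in several ways, but three rows in at most one.

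\begin{lem}\label{three}
If there are three distinct fringes along $\lambda$, then they are periodic.
\end{lem}
\begin{proof}
List the feet of all three fringes as $\dots<g_m<g_{m+1}<\cdots$. By Lemma~\ref{interleave}, $g_m$ and $g_{m+3}$ are consecutive feet of one fringe. Let $W_m$ be the cell word with interval $[g_m,g_{m+3}]$. Define
\[\Sigma_m=(u_1,u_2,u_3)\in R^3\]
to consist of the cyclic words $W_{m-2},W_{m-1},W_m$, each read from position $g_m$ in the direction of $\lambda$. See Figure~\ref{fig}.

\begin{figure}[h]\centering
\begin{tikzpicture}[scale=1.05]
\draw[thick] (-0.5,0)--(9.5,0);
\draw (0,0)--(0,1)--(2.25,1.5)--(4.5,1)--(4.5,0);
\draw (4.5,1)--(6.75,1.5)--(9,1)--(9,0);
\draw (1.5,0)--(1.5,-1)--(3.75,-1.5)--(6,-1)--(6,0);
\draw[dashed] (3,0)--(3.5,-0.8)--(5.75,-1.3)--(8,-0.8)--(7.5,0);
\foreach \x in {0,1.5,3,4.5,6,7.5,9} \fill (\x,0) circle (1.4pt);
\node[below] at (0,0) {$g_{m-2}$};
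\node[above] at (1.5,0) {$g_{m-1}$};
\node[above] at (3,0) {$g_m$};
\node[below] at (4.5,0) {$g_{m+1}$};
\node[above] at (6,0) {$g_{m+2}$};
\node[above] at (7.5,0) {$g_{m+3}$};
\node[below] at (9,0) {$g_{m+4}$};
\node[above] at (3.8,0) {$x$};
\node[above] at (5.15,0) {$y$};
\node[left] at (4.5,0.65) {$\rho$};
\node[right] at (9,0.65) {$\rho^+$};
\node at (2.25,0.95) {$W_{m-2}$};
\node at (6.75,0.95) {$W_{m+1}$};
\node at (2.3,-0.65) {$W_{m-1}$};
\node at (6.9,-0.55) {$W_m$};
\end{tikzpicture}
\caption{Three fringes along one line.}\label{fig}
\end{figure}

We claim that $\Sigma_m=\Sigma_{m'}$ implies $\Sigma_{m+1}=\Sigma_{m'+1}$. Put $x=\lambda[g_m,g_{m+1}]$ and $y=\lambda[g_{m+1},g_{m+2}]$. The word $u_k$ follows $\lambda$ exactly as far as $g_{m+k}$. So $x$ is the longest common prefix of $u_1,u_3$, and $xy$ is the longest common prefix of $u_2,u_3$. Therefore $\Sigma_m$ determines $x$ and $y$, and with them the first two entries of $\Sigma_{m+1}$.

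The third entry is
\[W_{m+1}=y\,y'\,\rho^+\,o\,\rho^{-1},\qquad y'=\lambda[g_{m+2},g_{m+4}],\]
where $\rho$ and $\rho^+$ are the rungs at $g_{m+1}$ and $g_{m+4}$, and $o$ is a concatenation of two pieces. The word $y'$ is a piece. Indeed, both $W_{m+1}$ and $W_{m+2}$ begin with $y'$ when read from $g_{m+2}$, and only the first leaves $\lambda$ at $g_{m+4}$.

Let $\tilde\rho$ be the rung at $g_{m'+1}$. Both $x\rho$ and $x\tilde\rho$ are prefixes of $u_1$, so by symmetry we may assume that $\rho$ is a prefix of $\tilde\rho$. Then $W_{m+1}$ and $W_{m'+1}$ both begin with $y$ and end with $\rho^{-1}$. If they were different, $\rho^{-1}y$ would be a piece, and $(\rho^{-1}y)\,y'\,\rho^+\,o$ would be a concatenation of five pieces. This contradicts $\Csix$ and proves the claim.

Since $R$ is finite, there is $q>0$ with $\Sigma_m=\Sigma_{m+q}$ for arbitrarily negative $m$. By the claim this holds for all $m$. As $\Sigma_m$ determines $\lambda[g_m,g_{m+1}]$, the number $g_{m+3q}-g_m$ is independent of $m$ and is a period of all three fringes.
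\end{proof}

\section{Flat closing}

We first note that the set of hexagons on which two honeycombs agree is locally convex.

\begin{lem}\label{convex}
If two honeycombs agree on three consecutive neighbours of a hexagon $H$, then they agree on $H$.
\end{lem}
\begin{proof}
Let $e_1,\dots,e_6$ be the consecutive sides of $H$, and let $H_i$ be the neighbour across $e_i$. Suppose the honeycombs agree on $H_1,H_2,H_3$. They give the same labels to $e_1,e_2,e_3$, so by Lemma~\ref{basic}(3) they give $H$ the same boundary word.

Let $v$ be the common vertex of $e_3$ and $e_4$. Let $a$ be the label of the side $H_3\cap H_4$, directed towards $v$; it is the same in both honeycombs. The two labels of $e_4$ are prefixes of the boundary word of $H$ read from $v$. Let $e$ be the shorter one. Then $ae$ begins the boundary word of $H_4$ in both honeycombs, and it is not a piece by Lemma~\ref{basic}(3). So these two boundary words are equal. By Lemma~\ref{basic}(2) the labels of $e_4$ are equal. The same argument applies to $e_6$, and the label of $e_5$ is what remains of the boundary word of $H$.
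\end{proof}

Call a row of a honeycomb \emph{periodic} if it defines a periodic fringe along one of its two lines.

\begin{prop}\label{periodic}
If there is a honeycomb, then there is a doubly periodic honeycomb.
\end{prop}
\begin{proof}
When a direction of rows is fixed, we regard it as horizontal and number the rows from bottom to top.

\setcounter{step}{0}
\begin{step}
It suffices to find a honeycomb with a periodic row.
\end{step}
Suppose a row defines a periodic fringe along one of its lines, with $n$ feet in a period. By Lemma~\ref{basic}(2), the cell words determine the labels of the rungs. Hence they determine the word on the other line of the row, and the fringe that the row defines there. So this fringe is also periodic with $n$ feet in a period. By Lemma~\ref{sameperiod} the same is true of the two adjacent rows, and by induction of all rows. The honeycomb is therefore invariant under the horizontal translation by $n$ hexagons.

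A row has only finitely many labellings that are invariant under this translation. So two distinct rows have labellings that differ by a translation. Repeating the strip between them gives a doubly periodic honeycomb.

\smallskip
From now on suppose that no honeycomb has a periodic row, in any of the three directions.

\begin{step}
If two honeycombs agree on all hexagons of a row, then they agree on all hexagons of the adjacent rows.
\end{step}
Suppose they agree on row $0$. Along the line between rows $0$ and $1$ they have the same word, and row $1$ has the same feet. By Lemma~\ref{interleave} row $1$ has the same cell words, and hence the same rungs. So the line between rows $1$ and $2$ carries the same word $\lambda$ in both honeycombs, and row $1$ defines the same fringe $F$ along it.

Row $2$ of each honeycomb defines a fringe along $\lambda$ different from $F$. If these two fringes were distinct, $F$ would be periodic by Lemma~\ref{three}. So they have the same feet. This means that the upper sides of row $1$ have the same labels. The argument for row $-1$ is the same.

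\begin{step}
There are only finitely many honeycombs.
\end{step}
By Step 2 and compactness there is $n$ with the following property. If two honeycombs agree on $2n+1$ consecutive hexagons of a row, then they agree on all neighbours of the middle one.

Let $m\geq2n+2$, and suppose that two honeycombs agree on $K_m$. The hexagons of $K_{m+1}$ that are not in $K_m$ form a ring. It consists of six corner hexagons, which have one neighbour in $K_m$, separated by six segments of hexagons with two neighbours in $K_m$. By the choice of $n$, the honeycombs agree on at least one hexagon in each segment. By Lemma~\ref{convex} the agreement spreads along each segment, and then to the corners. So they agree on $K_{m+1}$, and by induction everywhere. Thus a honeycomb is determined by its restriction to $K_{2n+2}$.

\smallskip
By Step 3 each honeycomb has only finitely many translates, so its rows are periodic. This contradicts our assumption.
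\end{proof}

Step 3 is an instance of the principle of Boyle and Lind \cite{BL} that an infinite planar subshift has a nonexpansive direction.

\begin{proof}[Proof of Theorem~\ref{closing}]
Hyperbolic groups do not contain $\Z^2$. If $G$ is not hyperbolic, then there is a honeycomb by Lemma~\ref{nohoneycomb}, and a doubly periodic one by Proposition~\ref{periodic}. So $G$ contains $\Z^2$ by Lemma~\ref{embed}.

The algorithm is Wang's. Search simultaneously for an $m$ such that $K_m$ has no labelling, and for a doubly periodic honeycomb. By compactness and Proposition~\ref{periodic} exactly one search succeeds. In the first case $G$ is hyperbolic, and in the second it is not.
\end{proof}

A free factor that is a free group affects neither hyperbolicity nor the presence of $\Z^2$. So Theorem~\ref{closing} also holds for fundamental groups of compact $\Csix$ complexes.

\section{The main theorem}

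We first build a complex $S$ whose fundamental group has a central element $h$. Its universal cover consists of parallel lines joined by rows of hexagons, three at each line. We then attach an annulus that conjugates two loops $b$ and $c$ which cross the rows in the two oblique directions.

\subsection{Three permutations}
Consider the permutations $\pi_0=(0\,1\,2)$ and $\sigma_0=(2\,3)$ of $\{0,1,2,3\}$. We compose from right to left. Then $\delta=\pi_0^{-1}\sigma_0=\pi_0^2\sigma_0$ is the $4$-cycle $(0\,2\,3\,1)$. On the set $V=\{0,1,2,3\}\times\Z/4$ define
\[\pi(d,j)=(\pi_0d,\,j+1),\qquad\sigma(d,j)=(\sigma_0d,\,j+2).\]
Put $z=\pi^3$, $\beta=\pi^2\sigma$ and $\gamma=\pi^{-1}\sigma$. Then
\[z(d,j)=(d,j-1),\qquad\beta(d,j)=(\delta d,j),\qquad\gamma(d,j)=(\delta d,j+1).\]
Let $o=(0,0)$. The following properties can be read off from these formulas.
\begin{enumerate}[(a)]
\item The permutation $\sigma$ is an involution without fixed points, $z$ commutes with $\pi$ and $\sigma$, and $\beta=z\gamma$. Each of $z,\beta,\gamma$ has order $4$.
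\item The points $z^j\gamma^io$ with $0\leq i,j\leq3$ are the sixteen points of $V$.
\item The set $\cB=\{o,\beta o,\beta^2o,\beta^3o\}$ has four elements and is disjoint from $\sigma\cB$.
\end{enumerate}

\subsection{The complex $S$}
The vertex set of $S$ is $V$. For each $v\in V$ there is an edge $x_v$ from $v$ to $\pi v$, and an edge $t_v$ from $v$ to $\sigma v$, with $t_{\sigma v}=t_v^{-1}$. We call the edges $t_v$ \emph{rungs}. Let
\[a_v=x_v\,x_{\pi v}\,x_{\pi^2v},\]
which is a path from $v$ to $zv$. For each pair $\{v,\sigma v\}$ attach one $2$-cell $H_v=H_{\sigma v}$, called a \emph{hexagon}, along
\[a_v\,t_{zv}\,a_{\sigma v}^{-1}\,t_v^{-1}.\]
There are eight hexagons, and $S$ is connected by (b).

The path $b_v=t_v\,x_{\sigma v}\,x_{\pi\sigma v}$ goes from $v$ to $\beta v$, and the path $c_v=t_v\,x_{\gamma v}^{-1}$ goes from $v$ to $\gamma v$. Define three loops at $o$ by
\[b=b_o\,b_{\beta o}\,b_{\beta^2o}\,b_{\beta^3o},\qquad
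c=c_o\,c_{\gamma o}\,c_{\gamma^2o}\,c_{\gamma^3o},\qquad
h=a_o\,a_{zo}\,a_{z^2o}\,a_{z^3o}.\]

\subsection{The complex $X$}
Subdivide each edge of $S$ at its midpoint. Name the three half-edges leaving $v$ so that
\[x_v=p_v\,q_{\pi v}^{-1},\qquad t_v=r_v\,r_{\sigma v}^{-1}.\]
Put
\[B_v=r_{\sigma v}^{-1}\,x_{\sigma v}\,x_{\pi\sigma v}\,r_{\beta v},\qquad C_v=p_v^{-1}\,t_v\,q_{\sigma v}.\]
The path $B_v$ goes from the midpoint of $t_v$ to that of $t_{\beta v}$. The path $C_v$ goes from the midpoint of $x_v$ to that of $x_{\gamma v}$. The loops $B_oB_{\beta o}B_{\beta^2o}B_{\beta^3o}$ and $C_oC_{\gamma o}C_{\gamma^2o}C_{\gamma^3o}$ are cyclic permutations of $b$ and $c$.

For each $i\in\Z/4$ add an edge $s_i$ from the initial point of $B_{\beta^io}$ to the initial point of $C_{\gamma^io}$. Attach a $2$-cell $Q_i$ along
\[s_i\;C_{\gamma^io}\;s_{i+1}^{-1}\;B_{\beta^io}^{-1}.\]
The resulting complex is $X$. It is $S$ with an annulus attached along $b$ and $c$. It has twelve $2$-cells, and all attaching maps are immersions.

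\subsection{The complex $X'$}
The rungs of $S$ are pairwise disjoint arcs. Collapse each of them to a point, and do not subdivide the edges $x_v$. The hexagons become $2$-cells attached along $a_va_{\sigma v}^{-1}$. The loops $b$ and $c$ become concatenations of the paths
\[B'_v=x_{\sigma v}\,x_{\pi\sigma v},\qquad C'_v=x_{\gamma v}^{-1}.\]
Add edges $s_i$ and $2$-cells $Q'_i$ as before, with $B',C'$ in place of $B,C$. The resulting complex $X'$ is homotopy equivalent to $X$.

\subsection{Proof of the main theorem}
The first two steps verify the small cancellation conditions. The next two describe $G=\pi_1X$, and the last two exclude the actions.

\setcounter{step}{0}
\begin{step}
The complex $X$ satisfies $\Csix$.
\end{step}
\begin{proof}
We apply Lemma~\ref{barrier}. In the boundary of $Q_i$ the paths $B$ and $C$ are flanked by $s$-edges. So a path without $s$-edges can occur only in a hexagon, inside one $B_u^{\pm1}$ with $u\in\cB$, or inside one $C_u^{\pm1}$.

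We begin with the hexagons. For $v\in V$ define three subpaths of $t_v^{-1}a_vt_{zv}$ by
\[
L_v=\begin{cases}t_v^{-1}x_v&\text{if }\sigma v\in\cB,\\ r_v^{-1}x_v&\text{otherwise,}\end{cases}
\qquad
N_v=\begin{cases}x_{\pi^2v}\,t_{zv}&\text{if }zv\in\cB,\\ x_{\pi^2v}\,r_{zv}&\text{otherwise,}\end{cases}
\]
and $M_v=q_{\pi v}^{-1}\,x_{\pi v}\,p_{\pi^2v}$.

Each of these occurs only once in the hexagons. Indeed, there $r_v^{-1}x_v$ occurs only at the start of $a_v$, and $x_{\pi^2v}r_{zv}$ only at its end. The path $M_v$ meets three consecutive $x$-edges, which must be those of $a_v$.

None of the three occurs in a path $C_u^{\pm1}$, since each contains a whole $x$-edge. The path $M_v$ does not occur in $B_u^{\pm1}$, which has only two $x$-edges. The path $r_v^{-1}x_v$ occurs in $B_u^{\pm1}$ only as the beginning of $B_{\sigma v}$. If $\sigma v\in\cB$, then $L_v$ extends beyond this beginning. Likewise $x_{\pi^2v}r_{zv}$ occurs only as the end of $B_u$ with $\beta u=zv$. If $u\in\cB$, then $zv\in\cB$ and $N_v$ extends beyond this end. Thus $L_v,M_v,N_v$ are barriers.

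The boundary of $H_v$ now has the six barriers $L_v,M_v,N_v,L_{\sigma v},M_{\sigma v},N_{\sigma v}$. The interiors of $L_v,M_v,N_v$ are disjoint, and so are those of the other three. An overlap between the two triples can only be the midpoint of a rung. It would require both $v,\sigma v\in\cB$ or both $zv,\sigma zv\in\cB$, which is excluded by (c).

We turn to $Q_i$. The edge $s_i$ occurs twice in all the boundary cycles, once in $\partial Q_i$ and once in $\partial Q_{i-1}$. Read in the direction of $s_i$, these two occurrences are
\[r_{\sigma\beta^io}\;s_i\;p_{\gamma^io}^{-1}\qquad\text{and}\qquad r_{\beta^io}\;s_i\;q_{\sigma\gamma^{i-1}o}^{-1}.\]
They differ both before and after $s_i$. So the four paths of length two centred at the endpoints of the $s$-edges in $\partial Q_i$ are barriers.

The path $B_{\beta^io}$ is a barrier. It has exactly two $x$-edges between two half-rungs, whereas a hexagon has three, and it differs from the other paths $B_u^{\pm1}$ and $C_u^{\pm1}$. The path $C_{\gamma^io}$ is a barrier too. In it a rung is flanked by one $p$-edge and one $q$-edge, whereas in a hexagon a rung is flanked by two $p$-edges or two $q$-edges. It differs from the other paths $C_u^{\pm1}$, and no $B_u$ contains a whole rung. These six barriers have disjoint interiors.
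\end{proof}

\begin{step}
The complex $X'$ satisfies $\CT$.
\end{step}
\begin{proof}
In the cycle $a_va_{\sigma v}^{-1}$, the paths $a_v$ and $a_{\sigma v}^{-1}$ occur only once in $X'$. So do the two paths of length two at which the orientation of the $x$-edges changes. These are four barriers with disjoint interiors.

The two occurrences of $s_i$ are preceded by $x$-edges with opposite orientations, and followed by $x$-edges with opposite orientations. So in $\partial Q'_i$ the four paths of length two centred at the endpoints of the $s$-edges are barriers. This proves $\mathrm C(4)$.

For $\mathrm T(4)$ we show that the links are bipartite. A vertex of $X'$ is a pair $\{v,\sigma v\}$. In its link, let $v^+$ denote the initial end of $x_v$, and $v^-$ the terminal end of $x_{\pi^{-1}v}$. Colour $v^+,(\sigma v)^-$ black and $v^-,(\sigma v)^+$ white. A corner between two $x$-edges joins $u^-$ to $u^+$, or $u^+$ to $(\sigma u)^+$, or $u^-$ to $(\sigma u)^-$, for some $u\in\{v,\sigma v\}$. In each case the colours differ.

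The initial end of $s_i$ is joined only to $u^-$ and $(\sigma u)^+$, where $u=\beta^io$. Its terminal end is joined only to $u^+$ and $(\sigma u)^-$, where $u=\gamma^io$. In both cases the two neighbours have the same colour, and we give the end of $s_i$ the other one.
\end{proof}

\begin{step}
In $\pi_1(S,o)$ the element $h$ is central and $b=ch$. In $H_1(S;\R)$ we have $[c]=-\frac13[h]$ and $[b]=\frac23[h]$.
\end{step}
\begin{proof}
By (a), $z$ acts on the $1$-skeleton of $S$. For every edge path $P$ from $v$ to $w$ there is a homotopy
\begin{equation}\label{slide}
P\,a_w\simeq a_v\,z(P)
\end{equation}
relative to the endpoints. For $P=x_v$ the two paths are equal, and for $P=t_v$ they bound $H_v$. The general case follows by inversion and concatenation.

Let $h_v=a_va_{zv}a_{z^2v}a_{z^3v}$. Applying \eqref{slide} four times gives $Ph_w\simeq h_vP$. So $h=h_o$ is central, and all the loops $h_v$ are homologous.

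Next, $b_v\simeq c_va_{\gamma v}$ and $\beta^io=z^i\gamma^io$. Substitute this in $b$, and use \eqref{slide} to move the four paths $a$ to the right. The factor $c_{\beta^io}=z^i(c_{\gamma^io})$ is passed by $i$ of them and becomes $c_{\gamma^io}$. This gives $b\simeq ch$.

Let $\xi$ be the $1$-cycle $\sum_{v\in V}x_v$. The chain $\sum_{v\in V}h_v$ equals $12\xi$, so $16[h]=12[\xi]$. By \eqref{slide} the four loops $z^j(c)$ are homologous to $c$. By (b) their sum is $\sum_{v\in V}c_v$. In this sum the rungs cancel in pairs, and it equals $-\xi$. Hence $4[c]=-[\xi]=-\frac43[h]$. The formula for $[b]$ follows from $b=ch$.
\end{proof}

\begin{step}
The element $h$ has infinite order in $G$, and $b$ and $c$ are conjugate in $G$.
\end{step}
\begin{proof}
The signed number of $x$-edges in a loop defines a homomorphism $\pi_1S\to\Z$. It sends $h,b,c$ to $12,8,-4$, so all three have infinite order in $\pi_1S$. Therefore $G$ is an HNN extension of $\pi_1S$ in which the stable letter conjugates $b$ to $c$, and $\pi_1S$ embeds in $G$.
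\end{proof}

For an isometry $g$ of a CAT(0) space $Y$ write $|g|=\inf_{y\in Y}d(y,gy)$. Recall that $g$ is \emph{semisimple} if the infimum is attained, and \emph{hyperbolic} if moreover $|g|>0$.

\begin{step}
In no isometric action of $G$ on a complete \emph{CAT(0)} space is $h$ hyperbolic.
\end{step}
\begin{proof}
Suppose that $h$ is hyperbolic. By \cite[Theorem II.6.8]{BH}, the set $\mathrm{Min}(h)$ of points with least displacement splits as $Y_0\times\R$, and $h$ acts trivially on $Y_0$. Moreover, every isometry $g$ that commutes with $h$ preserves $\mathrm{Min}(h)$. It acts there as an isometry $g_0$ of $Y_0$ times a translation of $\R$ by some $\tau(g)$, where $\tau(h)=|h|$. Since $\mathrm{Min}(h)$ is closed and convex, $|g|$ can be computed in it \cite[Proposition II.6.2]{BH}. So
\[|g|^2=|g_0|^2+\tau(g)^2.\]

By Step 3 this applies to all $g\in\pi_1S$, and $\tau\colon\pi_1S\to\R$ is a homomorphism. Hence $\tau(c)=-\frac13|h|$ and $\tau(b)=\frac23|h|$. Also $b=ch$, so $b$ and $c$ induce the same isometry of $Y_0$. It follows that
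\[|b|^2-|c|^2=\Big(\frac49-\frac19\Big)|h|^2>0.\]
But $b$ and $c$ are conjugate in $G$, so $|b|=|c|$. This is a contradiction.
\end{proof}

\begin{step}
No finite index subgroup of $G$ acts properly by semisimple isometries on a complete \emph{CAT(0)} space.
\end{step}
\begin{proof}
Suppose a subgroup $N$ of finite index $k$ has such an action on $Y$. We may assume that $N$ is normal. Consider the induced action of $G$ on the product $Y^k$. The element $h^k$ lies in $N$ and preserves each factor, where it acts as one of its $G$-conjugates acts on $Y$. These conjugates are semisimple, and they have infinite order by Step 4. By properness they are hyperbolic. So $h^k$ is hyperbolic on $Y^k$, and then so is $h$, by \cite[Theorem II.6.8(2)]{BH}. This contradicts Step 5, and completes the proof of Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The complexes $X$ and $X'$ give a finite $\Csix$ presentation and a finite $\CT$ presentation, each of a group of the form $G*F$ with $F$ free. A proper cocompact action on a proper CAT(0) space is by semisimple isometries \cite[Proposition II.6.10]{BH}. So is a cellular action on a finite-dimensional CAT(0) cube complex \cite{Br}. Properness and semisimplicity pass to subgroups, so Theorem~\ref{main} gives the first assertion. Groups with finite $\Csix$ presentations are systolic by a theorem of Wise, see \cite{OP}. Groups with finite $\CT$ presentations are quadric \cite{Ho}.
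\end{proof}

\begin{thebibliography}{99}

\bibitem{BW}
H. Bigdely and D. T. Wise.
\newblock $C(6)$ groups do not contain $F_2\times F_2$.
\newblock {\em J. Pure Appl. Algebra}, 217:22--30, 2013.

\bibitem{BL}
M. Boyle and D. Lind.
\newblock Expansive subdynamics.
\newblock {\em Trans. Amer. Math. Soc.}, 349:55--102, 1997.

\bibitem{Br}
M. R. Bridson.
\newblock On the semisimplicity of polyhedral isometries.
\newblock {\em Proc. Amer. Math. Soc.}, 127:2143--2146, 1999.

\bibitem{BH}
M. R. Bridson and A. Haefliger.
\newblock {\em Metric spaces of non-positive curvature}.
\newblock Springer-Verlag, Berlin, 1999.

\bibitem{Dtor}
K. Duda.
\newblock Torsion subgroups of small cancellation groups.
\newblock {\em Groups Geom. Dyn.}, published online, 2025.

\bibitem{Dflat}
K. Duda.
\newblock The small cancellation flat torus theorem.
\newblock arXiv:2601.11991.

\bibitem{Ge}
S. M. Gersten.
\newblock The automorphism group of a free group is not a CAT(0) group.
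\newblock {\em Proc. Amer. Math. Soc.}, 121:999--1002, 1994.

\bibitem{Gr}
M. Gromov.
\newblock Asymptotic invariants of infinite groups.
\newblock In {\em Geometric group theory, Vol. 2}, London Math. Soc. Lecture Note Ser. 182. Cambridge Univ. Press, 1993.

\bibitem{Gui}
H. Gui.
\newblock Graphical $C(3)$--$T(6)$ implies CAT(0).
\newblock arXiv:2601.09751.

\bibitem{Ho}
N. Hoda.
\newblock Quadric complexes.
\newblock {\em Michigan Math. J.}, 69:241--271, 2020.

\bibitem{Hr}
G. C. Hruska.
\newblock Nonpositively curved 2-complexes with isolated flats.
\newblock {\em Geom. Topol.}, 8:205--275, 2004.

\bibitem{IS}
S. V. Ivanov and P. E. Schupp.
\newblock On the hyperbolicity of small cancellation groups and one-relator groups.
\newblock {\em Trans. Amer. Math. Soc.}, 350:1851--1894, 1998.

\bibitem{Ja}
K. Jankiewicz.
\newblock The fundamental theorem of cubical small cancellation theory.
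\newblock arXiv:1401.4995.

\bibitem{JS}
T. Januszkiewicz and J. \'Swi\c{a}tkowski.
\newblock Simplicial nonpositive curvature.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 104:1--85, 2006.

\bibitem{KL}
M. Kapovich and B. Leeb.
\newblock Actions of discrete groups on nonpositively curved spaces.
\newblock {\em Math. Ann.}, 306:341--352, 1996.

\bibitem{KP}
J. Kari and P. Papasoglu.
\newblock Deterministic aperiodic tile sets.
\newblock {\em Geom. Funct. Anal.}, 9:353--369, 1999.

\bibitem{LS}
R. C. Lyndon and P. E. Schupp.
\newblock {\em Combinatorial group theory}.
\newblock Springer-Verlag, Berlin, 1977.

\bibitem{MW}
J. P. McCammond and D. T. Wise.
\newblock Fans and ladders in small cancellation theory.
\newblock {\em Proc. London Math. Soc. (3)}, 84:599--644, 2002.

\bibitem{MP}
Z. Munro and H. Petyt.
\newblock Coarse obstructions to cocompact cubulation.
\newblock Preprint, 2024.

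\bibitem{OAI}
OpenAI.
\newblock A hyperbolic group with no geometric CAT(0) action.
\newblock Preprint, 2026. \url{https://github.com/openai/math}.

\bibitem{OP}
D. Osajda and T. Prytu{\l}a.
\newblock Classifying spaces for families of subgroups for systolic groups.
\newblock {\em Groups Geom. Dyn.}, 12:1005--1060, 2018.

\bibitem{Wcub}
D. T. Wise.
\newblock Cubulating small cancellation groups.
\newblock {\em Geom. Funct. Anal.}, 14:150--214, 2004.

\end{thebibliography}

\end{document}
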